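# On the Hausdorff measure of the Julia set of a critical circle map

Claude

*Autonomous unpublished manuscript*

## §1. Statement of the result.

In this note we find the exact Hausdorff gauge for a class of Julia sets of dimension two. Let $\mathbb T$ be the unit circle, and let $\mathcal H^\varphi$ be the Hausdorff measure with gauge
$$\varphi(r)=r^2\sqrt{\log(1/r)\,\log\log\log(1/r)}.$$

> **Theorem.** Let $f$ be a rational map which restricts to an orientation preserving homeomorphism of $\mathbb T$, with irrational rotation number of bounded type and exactly one critical point on $\mathbb T$. Assume that the other critical points are attracted to attracting cycles. Then its Julia set $J$ has the following properties.
>
> (i) $0<\mathcal H^\varphi(J)<\infty$.
>
> (ii) The area of the $\epsilon$-neighborhood of $J$ is comparable to $(\log 1/\epsilon)^{-1/2}$.
>
> (iii) The orbit of $\mathcal H^\varphi$-almost every point of $J$ tends to $\mathbb T$.

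Lyubich [L1] and Shishikura proved that a quadratic Julia set has zero area unless the map has an irrational indifferent cycle or is infinitely renormalizable. Many of these null sets have dimension two [Sh], and Lyubich [L2] asked which geometric measure is natural on a Julia set of zero area and dimension two. For Kleinian groups the answer is known. Sullivan [S1] constructed such limit sets, and Bishop and Jones [BJ] proved that $\varphi$ is the exact gauge for degenerate groups of bounded geometry.

Rational maps need not follow this pattern. Their Julia sets can have positive area [BC], [AL2], while the Feigenbaum Julia set has dimension less than two [DS]. Avila and Lyubich [AL1] explain these alternatives by the drift of typical orbits through the renormalization levels. The Kleinian picture corresponds to their *balanced* case of zero drift. We know of no earlier Julia set of zero area and dimension two whose exact gauge has been found.

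The Theorem applies to the Blaschke products used to model Siegel disks:

> **Corollary.** If $z\mapsto e^{2\pi it}z^2(z-3)/(1-3z)$ has a rotation number of bounded type on $\mathbb T$, then its Julia set has positive and finite $\mathcal H^\varphi$-measure.

For these maps Petersen [P1] proved zero area for the part of $J$ that survives in the Siegel model. Lim [Li] asked about the area and dimension of the whole of $J$, for these and more general invariant curves. We do not treat his case of unequal inner and outer criticality, rotation numbers of unbounded type, or the quadratic polynomials excluded in [L1].

The drift vanishes because odd powers preserve the hyperbolic area $dx\,dy/y^2$. We use this to show that the densities of a conformal measure on dyadic squares form a martingale whose steps are bounded and non-degenerate. The passage from such a martingale to the gauge follows ideas of Makarov [M] and of [BJ].

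## §2. Orbits near the circle.

Let $c\in\mathbb T$ be the critical point, $d\ge3$ its odd local degree, and $v=f(c)$. There are other critical points, so there are attracting cycles. By the classification of Fatou components, their basins make up the Fatou set. Thus $J$ is nowhere dense and contains $\mathbb T$. The map commutes with the reflection in $\mathbb T$.

We may assume $0,\infty\notin J$ and use the logarithmic coordinate $z=x+iy\in\mathbb C/\mathbb Z$, in which $\mathbb T=\{y=0\}$. Denote area by $\lambda$, and by $C$ various constants depending only on $f$.

Choose bounded symmetric neighborhoods $U_0$ and $U=f^{-1}U_0$ of $J$ such that $\overline U\subset U_0$, $J=\bigcap f^{-n}U$, and $U_0$ misses the orbits of the other critical points. An orbit $z_k=f^kz=x_k+iy_k$ is followed only while it stays in $U$.

The word *hyperbolic* and the norm $\|Df\|$ refer to the Poincaré metric of $\Omega=U_0\setminus\mathbb T$. On $U$ its density is comparable to $1/|y|$, and asymptotic to $1/|y|$ as $y\to0$. Since $f:f^{-1}\Omega\to\Omega$ is a covering, all inverse branches $\psi$ of the iterates exist on simply connected subsets of $\Omega$ and contract this metric. By the Koebe Theorem, the functions $\log|\psi'|$ have uniformly bounded hyperbolic gradients on $U\setminus\mathbb T$.

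Define the *cones*
$$\mathcal C_\kappa=\{z\in U\setminus\mathbb T:\ |y|\ge\kappa|z-c|\}.$$
As $z\to c$ in a cone,
$$\|Df(z)\|^{-1}=\frac{|\sin d\alpha|}{d\,|\sin\alpha|}+o(1),\qquad \alpha=\arg(z-c).$$
Hence *a backward orbit contracts by a factor $\theta(\kappa)<1$ each time it lands in $\mathcal C_\kappa$.*

By the Herman–Świątek Theorem (see [P2]), $f|\mathbb T$ is quasisymmetrically conjugate to a rotation. So its invariant probability measure $\mu$ satisfies, for arcs $I\subset I'$,
$$C^{-1}(|I|/|I'|)^{C}\le\mu(I)/\mu(I')\le C(|I|/|I'|)^{1/C}.\tag1$$
Let $T(x,s)$ be the arc of $\mu$-radius $s$ about $x\in\mathbb T$, and let $r(x,s)$ be its length.

Suppose that $c\notin T(f^ix,s)$ for $i<j$. Then the real branch of $f^{-j}$ extends to a disk about $f^jx$ of radius comparable to $r(f^jx,s)$, because both half-disks lie in $\Omega$. By (1) and the Koebe Theorem, $f^j$ is univalent on $B(x,\epsilon_1r(x,s))$ for a fixed $\epsilon_1>0$, and on this disk
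$$|Df^j|\asymp r(f^jx,s)/r(x,s),\qquad |{\rm Im}\,f^jz|\asymp|Df^j|\,|y|.\tag2$$

As the rotation number has bounded type, an orbit segment of length $C/s$ meets every arc of measure $s$, and it meets each such arc a bounded number of times. If $c\in T(x,s)$, then $f'(x)\le Cr(fx,s)/r(x,s)$. So the upper bound for $Df^j(x)$ in (2) holds for all $j\le C/s$. The arcs $T(f^jx,s)$ overlap boundedly and their lengths tend to zero with $s$. Therefore
$$\sum_{j\le C/s}Df^j(x)^2=o\big(r(x,s)^{-2}\big)\quad\text{as }s\to0,\text{ uniformly in }x.\tag3$$

Define the *level* of a point by
$$\ell(z)=-\log\int_{\mathbb T}\max\big(0,1-|x-\xi|/|y|\big)\,d\mu(\xi),\qquad \ell|\mathbb T=\infty .$$
By (1), $\ell$ is hyperbolically Lipschitz and $1+\ell\asymp1+\log^+(1/|y|)$. Moreover, for large $t$ each half of $\mathcal C_\kappa\cap\{t\le\ell\le t+j\}$ has hyperbolic diameter $O(j+1)$.

> **Lemma 1.** There is a cone $\mathcal C=\mathcal C_\kappa$, containing $U\setminus f^{-1}U$, with the following properties.
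>
> (a) For every $z\in U\setminus\mathbb T$ there is $k\ge0$ such that $z_k\in\mathcal C$, $\|Df^k(z)\|\le C$, and $|\ell(z_j)-\ell(z)|\le C$ for $j\le k$.
>
> (b) On $\mathcal C$ we have $\ell\circ f\ge\ell-C$. The set of $z\in\mathcal C$ with $\ell(z)\le t$ and $\ell(fz)\ge t+j$ has measure at most $Ce^{-j/C}$ with respect to $y^{-2}d\lambda$.

**Proof.** (a) If $|y|$ is not small, take $k=0$. Otherwise choose $s$ with $|y|=\epsilon_1r(x,s)/2$, and let $k$ be the first time at which $c\in T(f^kx,s)$. By (2),
$$|y_j|\asymp|z_j-f^jx|\asymp r(f^jx,s)\qquad\text{for } j\le k.$$
All three assertions follow.

(b) Let $r=|z-c|$ and $|{\rm Im}\,fz|=\epsilon r^d$. We have $\mu(B(v,r^d))\asymp\mu(B(c,r))$, so (1) gives
$$-C\le\ell(fz)-\ell(z)\le C+C\log^+(1/\epsilon).$$
Among the points of $\mathcal C$ with level in $[n,n+1]$, those with $|{\rm Im}\,fz|\le\epsilon r^d$ have measure $O(\epsilon)$. Now sum over $n\le t$. ∎

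Thus the level drops by a bounded amount between visits to $\mathcal C$. So for a suitable constant $C_1$ the sets
$$W_t=\mathcal C\cap\{t\le\ell\le t+C_1\}$$
are *barriers*: an orbit starting close enough to $\mathbb T$ cannot reach a level below $t$ without first visiting $W_t$.

> **Lemma 2.** There is $\epsilon_0>0$ with the following property. For every $z\in J$ and every small $r$, some iterate $f^k$ is univalent on $B(z,4r)$ and satisfies $r|Df^k(z)|\ge\epsilon_0|y_k|$.

**Proof.** Either the orbit lands on $\mathbb T$, or it visits $\mathcal C$ infinitely often and $\|Df^k(z)\|\to\infty$. So there is a first $k$ for which the inequality holds. Suppose $k>0$. The map $f$ is univalent on $B(z_{k-1},|y_{k-1}|/C)$. By the Koebe Theorem, the pull-back of this disk to $z$ contains $B(z,4r)$ if $\epsilon_0$ is small. ∎

## §3. The Poincaré series.

Put
$$Lg(w)=\sum_{fz=w}\frac{g(z)}{|f'(z)|^2},\qquad \Xi=\sum_{k\ge0}L^k1 .$$
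Every component of $\Omega$ contains a disk in $U_0\setminus\overline U$, and the successive preimages of this disk are disjoint. By the Koebe Theorem, $\Xi$ is finite on $\Omega$ and $\log\Xi$ is hyperbolically Lipschitz on $U\setminus\mathbb T$.

A change of variables gives
$$\int_U g\,\Xi\,d\lambda=\int_U\sum_k g(z_k)\,d\lambda(z).\tag4$$
In particular, almost every orbit in $J$ tends to $\mathbb T$.

Let $\zeta_1,\dots,\zeta_d$ be the $d$-th roots of $w$. *Since $d$ is odd*, their arguments run modulo $\pi$ through a progression with step $\pi/d$. The product formula for the sine gives the first identity below, and the Laplacian of its logarithm gives the second:
$$\prod_j|{\rm Im}\,\zeta_j|=2^{1-d}|{\rm Im}\,w|,\qquad \sum_j\frac1{|d\zeta_j^{d-1}|^2({\rm Im}\,\zeta_j)^2}=\frac1{({\rm Im}\,w)^2}.\tag5$$

For a conformal map $h$ which is real on the real line, the function
$$\beta_h=\frac{|h'|^2}{({\rm Im}\,h)^2}-\frac1{y^2}=-\Delta\log\left|\frac{{\rm Im}\,h}y\right|$$
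is analytic across the line. On the line it equals $-\frac23Sh$, where $S$ is the Schwarzian derivative. Near $c$ we write $f=v+h^d$ with such an $h$.

Let $N=\{|y|<\delta\}$, and define $\mathcal L$ like $L$ but counting only preimages in $N$. The correction in the next lemma resembles the construction of coordinates with negative Schwarzian derivative in [GSS].

> **Lemma 3.** There are $\delta>0$ and a continuous function $\chi$ on $\mathbb T$ such that $\rho=y^{-2}-\chi(x)\asymp y^{-2}$ and $\sigma=\rho-\mathcal L\rho$ satisfies
> $$C^{-1}\le\sigma\le C(1+\mathcal L1)\quad\text{on } N\setminus\mathbb T.$$

**Proof.** Near $c$ we have $Sf\le-|x-c|^{-2}$. Fix $M>|\beta_h(c)|$ such that $M>\frac23\sup Sf$.

Take $\xi\in\mathbb T$ at $\mu$-distance $3s$ from $c$. Choose a continuous $\omega:\mathbb T\to[0,1]$ equal to $0$ on $T(\xi,s)$ and to $1$ outside $T(\xi,2s)$. Set
$$A\chi=(f')^2\,\chi\circ f,\qquad \chi=M\sum_{k\ge0}(\omega A)^k1\ \ge M.$$
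This sum has $O(1/s)$ non-zero terms, and $\chi-A\chi=M-(1-\omega)A\chi$. By (3), $A\chi=o(|x-c|^{-2})$ on $T(\xi,2s)$. So for a small fixed $s$,
$$\chi-A\chi+\beta_f>0\quad\text{on }\mathbb T\setminus\{c\}.\tag6$$

Let $w$ be close to $v$, and let $z^1,\dots,z^d$ be its preimages near $c$. By (5),
$$\sum_j\frac{\rho(z^j)}{|f'(z^j)|^2}=\frac1{({\rm Im}\,w)^2}-\sum_j\frac{\beta_h(z^j)+\chi({\rm Re}\,z^j)}{|f'(z^j)|^2}.$$
The last sum tends to $+\infty$ as $w\to v$. Omitting preimages outside $N$ only increases $\sigma$. So $\sigma\ge1$ in a disk about $v$ that does not depend on $\delta$.

For small $\delta$, a point $w$ outside this disk has at most one preimage $z\in N$. If it has none, then $\sigma=\rho$. Otherwise
$$|f'(z)|^2\sigma(w)=\beta_f(z)+\chi(x)-|f'(z)|^2\chi({\rm Re}\,w),$$
which is bounded below by (6) and continuity.

Close to $\mathbb T$, these two formulas also give the upper bound. Away from $\mathbb T$, use $\sigma\le\rho$. ∎

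The next lemma says that no net flux passes through the circle.

> **Lemma 4.** Let $E_0=N\setminus f^{-1}N$. Then $\int_N\sigma\,d\lambda=\int_{E_0}\rho\,d\lambda$.

**Proof.** For a bounded function $g$ that is smooth near $\mathbb T$, let $\Lambda(g)$ be the finite part of $\int_Ng\,y^{-2}d\lambda$. It is the ordinary integral if $g$ vanishes near $\mathbb T$. It equals $-\int\log|y|\,\Delta g\,d\lambda$ if $g$ is smooth with compact support in $N$.

We claim that for smooth $g$ supported close to $\mathbb T$,
$$|\Lambda(g\circ f)-\Lambda(g)|\le C\int_N|g\circ f|\,d\lambda .$$
By a partition of unity, assume that $g$ is supported in a small disk centered on $\mathbb T$. Preimages at a definite distance from $\mathbb T$ contribute an error of the required size. For a real conformal map $h$, a change of variables and integration by parts give
$$\Lambda(g\circ h)-\Lambda(g)=-\int\beta_h\,(g\circ h)\,d\lambda.$$
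For the power map, $\Lambda(g(z^d))=\Lambda(g)$ by the first identity in (5). The claim follows.

Now let $g$ be a cut-off function equal to $1$ for $|y|\le\epsilon$ and to $0$ for $|y|\ge2\epsilon$. Then
$$\int_N(1-g)\,\sigma\,d\lambda=\int_{E_0}\rho\,d\lambda+\int_N(g\circ f-g)\,\rho\,d\lambda .$$
By the claim, the last integral tends to $0$ with $\epsilon$. ∎

> **Lemma 5.** We have $\lambda(J)=0$, and $\Xi\asymp y^{-2}$ on $U\setminus\mathbb T$.

**Proof.** Let $K$ be the set of points that never leave $N$. Let $E_k$ be the set of points of $N$ that first leave it at time $k+1$, and put $E=\bigcup E_k$.

The functions $\mathcal L^n\rho$ decrease to a function $b$ with $\mathcal Lb=b$, and
$$\rho=\sum_{k\ge0}\mathcal L^k\sigma+b .$$
Integrating over $E_0$ and using Lemma 4, we get
$$\Phi:=\int_K\sigma\,d\lambda=\int_{E_0}b\,d\lambda=\int_{E_k}b\,d\lambda\quad\text{for all }k.$$

Fix a large $t$. For some $\eta>0$, every orbit starting in $E_k\cap\{|y|<\eta\}$ visits $W_t$ before it leaves $N$. Hence
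$$\Phi\le\int_{E_k\cap\{|y|\ge\eta\}}\rho\,d\lambda+\sum_{j\le k}\int_{E_{k-j}\cap W_t}b\,d\lambda .$$
The sets $E_k$ are disjoint, so letting $k\to\infty$ gives
$$\Phi\le\int_{E\cap W_t}\rho\,d\lambda .\tag7$$

Suppose $\lambda(K)>0$, so that $\Phi>0$. Take a density point $z$ of $K$ whose orbit avoids $\mathbb T$ and tends to it. The orbit visits $\mathcal C$ at times $k_i$ and at levels $t_i\to\infty$. One half of $W_{t_i}$ lies in the hyperbolic ball of a fixed radius $R$ about $z_{k_i}$.

Replacing $z$ by an iterate, we may assume that the $R$-balls about all the $z_k$ lie in $N$. The pull-backs of the balls about the $z_{k_i}$ then stay in $N$, have bounded distortion, and shrink to $z$. So the density of $E$ in that half of $W_{t_i}$ tends to zero. The same holds in the other half by symmetry. This contradicts (7).

Thus $\lambda(K)=0$, and so $\lambda(J)=0$. Also $\Phi=0$, whence $b=0$ almost everywhere. By Lemma 3, $\sum\mathcal L^k1\asymp y^{-2}$ almost everywhere on $N$.

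Finally, split each backward orbit at its first exit from $N$. This gives, on $N$,
$$\Xi=\sum_k\mathcal L^k\big(1+L(1_{U\setminus N}\,\Xi)\big).$$
The function in parentheses lies between $1$ and $C$, and $\Xi$ is continuous off $\mathbb T$. ∎

## §4. The conformal measure.

> **Lemma 6.** There is a symmetric probability measure $\nu$ with support $J$ such that $\nu(\mathbb T)=0$ and $\int Lg\,d\nu=\int g\,d\nu$ for all $g\ge0$.

**Proof.** We use the construction of [S2]. Put the mass $|Df^k(z)|^{-2}/\Xi(w)$ at each $z\in f^{-k}w$, $k\ge0$. Symmetrize, and take a weak limit $\nu$ as $w\to\mathbb T$.

Since $\Xi(w)\to\infty$, this is a measure on $J$ which satisfies the identity for $g$ vanishing at $c$. It has no atom at $v$, because the approximating measures give $B(v,\epsilon)$ a mass $O(\epsilon^{2-2/d})$. Formula (4) holds for $\nu$ whenever $g$ vanishes on $\mathbb T$.

An orbit visits $f^{-1}\mathbb T\setminus\mathbb T$ at most once, so the integral of $\Xi\,d\nu$ over this set is at most $1$. Near $c$ the set lies in a cone. By Lemma 5 and a change of variables, $|w-v|^{-2}$ is $\nu$-integrable on $\mathbb T$. So $\nu(I)\le C|I|^2$ for $I=T(v,s)$.

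The arcs $f^jI$ with $j\le C/s$ cover $\mathbb T$. Hence (3) gives $\nu(\mathbb T)=o(\nu(I)/|I|^2)$, that is, $\nu(\mathbb T)=0$. The support is all of $J$ because every open set meeting $J$ eventually covers $J$. ∎

By (4), $\nu$-almost every orbit avoids $\mathbb T$ and tends to it.

A *test function* for a disk $B$ of radius $r$ is a function supported in $B$ with Euclidean Lipschitz constant at most $r^{-3}$. Call a family of disks *even* if $|\int g\,d\nu|\le C$ for all its test functions with $\int g\,d\lambda=0$.

Let $H(B)$ be the $\nu$-integral of a standard bump function on $B$ with $\lambda$-integral $1$. In an even family, every test function satisfies
$$\int g\,d\nu=H(B)\int g\,d\lambda+O(1).$$
Disks of definite size are even because $\nu$ is finite. Evenness also passes to pull-backs of bounded distortion, since $L$ preserves both integrals.

> **Lemma 7.** The disks $B(w,|{\rm Im}\,w|/2)$ with $w\in\mathcal C$ are even.

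**Proof.** We may assume that $\ell(w)$ is large and ${\rm Im}\,w>0$. Take a test function with zero mean, add its mirror image, and call the sum $g$. Let $V\subset V'$ be the hyperbolic balls of radii $2$ and $3$ about $w$, together with their mirror images. Put
$$u=g/\Xi,\qquad F=\Xi^{-1}\sum_{k\ge0}L^kg .$$
By Lemma 5, $u$ has a bounded hyperbolic Lipschitz constant.

Let $Z$ be the set of points of $V$ that never return to $V$. For both $\lambda$ and $\nu$, almost every orbit starting in $V$ visits $Z$ exactly once. Therefore
$$\int_ZF\,\Xi\,d\lambda=\int g\,d\lambda=0,\qquad\int_ZF\,\Xi\,d\nu=\int g\,d\nu,\qquad\int_Z\Xi\,d\nu\le1,$$
where the inequality comes from (4). The first relation shows that the symmetric function $F$ vanishes somewhere in $V$. So $|F|\le O$ on $V'$, where $O$ is its oscillation on $V'$. It remains to bound $O$.

For an inverse branch $\psi$ of $f^k$ on the upper half of $V'$, put
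$$p_\psi=|\psi'|^2\,(\Xi\circ\psi)/\Xi.$$
The functions $\log p_\psi$ are uniformly Lipschitz. As $\Xi=1+L\Xi$, the $p_\psi$ are the path probabilities of a Markov chain on backward orbits which dies at a point $z$ with probability $1/\Xi(z)$. We have $F=\sum_\psi p_\psi\,u\circ\psi$. This function is Lipschitz on $V'$, since $\sum|\psi'|^2$ converges.

Call $j\in[0,k)$ a *visit* of $\psi$ if $f^j\psi(w)\in V$. Fix $n$. Let $\Psi_0$ be the set of branches with fewer than $n$ visits. Let $\Psi_1$ be the set of branches with exactly $n$ visits and $\psi(w)\in V$. Stopping the chain at its $n$-th visit gives
$$F=S+\sum_{\Psi_1}p_\psi\,F\circ\psi,\qquad S=\sum_{\Psi_0}p_\psi\,u\circ\psi,\qquad 1-\sum_{\Psi_1}p_\psi=\frac1\Xi\sum_{\Psi_0}|\psi'|^2 .\tag8$$
We need three estimates.

First, a bounded neighborhood of $V'$ lies in a fixed cone. So the branches in $\Psi_1$ contract by $\theta^n$ for some fixed $\theta<1$. For large $n$ their images lie in $V'$.

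Second, follow one path of the chain and consider the times at which the image of the upper half of $V'$ meets the support of $u$. Each of them contracts this image by a definite factor, so all but boundedly many of them are visits. Hence $S$ and its hyperbolic gradient are bounded by a constant $C_n$.

Third, let $B_0$ be the hyperbolic ball of radius $1/2$ about $w$. The last expression in (8) is at most $C\sum_{\Psi_0}\lambda(\psi B_0)$. If $z\in\psi B_0$ with $\psi\in\Psi_0$ of length $k$, then $k$ is one of the first $n$ times at which the orbit of $z$ lies in $B_0$. So this sum is at most $n$ times the area of the set of orbits that enter $B_0$. That area tends to $0$ as $\ell(w)\to\infty$, because almost every orbit avoids $\mathbb T$ and leaves $U$. Thus $\sum_{\Psi_1}p_\psi\ge1/2$ when $\ell(w)$ is large in terms of $n$.

Let $G$ be the supremum of the hyperbolic gradient of $F$ on $V'$. Differentiating (8) gives
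$$G\le C_n+CO+\theta^nG.$$
For two points $w',w''$ in the upper half of $V'$, the common part $\min(p_\psi(w'),p_\psi(w''))$ of the weights has total mass at least $c_0$ on $\Psi_1$, where $c_0>0$ does not depend on $n$. Compare the common parts by means of $G$, and the remaining parts by means of $\min F\le0\le\max F$. This gives
$$O\le2C_n+(1-c_0)O+6\theta^nG .$$
For a large fixed $n$, the last two inequalities bound $O$. ∎

For a dyadic square $Q$ put $X(Q)=\nu(Q)/\lambda(Q)$.

> **Lemma 8.** The family of all disks is even. Moreover, $|X(Q)-X(Q')|\le C$ whenever $Q'$ is a child or a neighbor of $Q$.

**Proof.** By Lemmas 1(a) and 7, the disks $B(w,\epsilon_2|{\rm Im}\,w|)$ are even for some $\epsilon_2>0$. Cover the complement of $\mathbb T$ with bounded overlap by Whitney disks $B_i$, so small that any two that meet lie in one of these even disks. Take a corresponding partition of unity. The values $H(B_i)$ for intersecting disks differ by $O(1)$, and mirror images have equal values.

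Let $g$ be a test function for a disk $B$ of radius $r$ at distance $O(r)$ from $\mathbb T$. The disks $B_i$ of radius about $2^{-j}r$ that meet $B$ have total area $O(2^{-j}r^2)$. Each is joined to a fixed disk $B_*$, or to its mirror image, by a chain of length $O(j+1)$. Since $\nu(\mathbb T)=0$, summing over the partition gives
$$\int g\,d\nu=H(B_*)\int g\,d\lambda+O\Big(\sum_j(j+1)2^{-j}\Big).$$
So such disks are even. By Lemma 2, all disks are even.

It follows that $\nu(B(z,r))\le Cr^2\log(1/r)$ for small $r$, so line segments have $\nu$-measure zero. Now repeat the summation above for a Whitney cover of the interior of $Q$, with $g=1/\lambda(Q)$. It gives $X(Q)=H(B)+O(1)$ for the inscribed disk $B$, and the second assertion follows. ∎

Let $g$ have Lipschitz constant at most $r^{-3}$ on a dyadic square $Q$ of side $r$. Write $g^i$ for its averages on the $i$-th generation of subsquares, and $X^i$ for the values of $X$ on them. Then
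$$\int_Qg\,d\nu-X(Q)\int_Qg\,d\lambda=\sum_{i\ge0}\int_Q(g^{i+1}-g^i)(X^{i+1}-X^i)\,d\lambda,\tag9$$
and $|g^{i+1}-g^i|\le C\min(\sup|g|,\,2^{-i}r^{-2})$. In particular, (9) is $O(\sqrt\epsilon)$ if $|g|\le\epsilon r^{-2}$.

Area has no flux through the levels, while $\nu$ has flux one. This forces $X$ to oscillate.

> **Lemma 9.** There is $R$ with the following property. For every $w\in\mathcal C$ of sufficiently high level there is a function $g$, supported in the hyperbolic $R$-ball about $w$, with Euclidean Lipschitz constant at most $C|{\rm Im}\,w|^{-3}$, such that
> $$\int g\,d\lambda=0,\qquad\int g\,d\nu\ge1/4.$$

**Proof.** Put $t=\ell(w)$ and $F=\min(1,\max(0,\ell-t))$. Let $\tau$ be a symmetric, hyperbolically Lipschitz function with values in $[0,1]$, equal to $1$ on $\mathcal C$ and to $0$ outside $\mathcal C_{\kappa/2}$. Along an orbit define
$$e_0(z)=0,\qquad e_{k+1}(z)=\tau(z_k)F(z_k)+(1-\tau(z_k))\,e_k(z).$$
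Thus $e_k\in[0,1]$ records the value of $F$ at the most recent visits to the cone. Set
$$u(\zeta)=\frac{\tau(\zeta)}{\Xi(\zeta)}\sum_{k\ge0}\ \sum_{f^kz=\zeta}\frac{F(\zeta)-e_k(z)}{|Df^k(z)|^2}.$$

*The function $u$ has a bounded hyperbolic Lipschitz constant.* Indeed, $e_k$ is an average of values of $F$ and $0$, and its derivative with respect to each $\tau(z_j)$ is at most $1$ in absolute value. The gradient of $\tau$ vanishes outside $\mathcal C_{\kappa/2}$, and the $i$-th backward visit to this cone is contracted by $\theta^i$.

*It is concentrated near level $t$.* Consider an orbit segment $z_0,\dots,z_k$, and let $z_i$ be its last point in $\mathcal C$ with $i<k$. By Lemma 1(a), the points $z_{i+1},\dots,z_k$ have the same level up to a constant. If there is no such $i$, this holds for the whole segment. By Lemma 1(b), it follows that $u=0$ where $\ell\le t-C$.

Now suppose $\ell(z_k)\ge t+j$ with $j$ large. Then $F(z_k)-e_k\ge0$, and this vanishes except in two cases:

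- $\ell(z_i)<t+1$ and $\ell(z_{i+1})\ge t+j-C$;
- there is no such $i$, and $\ell(z_0)\ge t+j-C$.

For a given $i$, or in the second case, the terms
$$\tau(z_k)\big(F(z_k)-e_k\big)=e_{k+1}-e_k$$
add up to at most $1$. By (4) and Lemmas 1(b) and 5,
$$\int_{\ell\ge t+j}u\,\Xi\,d\lambda\le Ce^{-j/C}.$$
Since $u$ is Lipschitz, we get $0\le u\le Ce^{-j/C}$ on $\{\ell\ge t+j\}$, with a new constant $C$.

*Its integrals telescope.* The estimates above and the bound $\nu(B(z,r))\le Cr^2\log(1/r)$ give absolute convergence. So for either measure, the integral of $u\,\Xi$ is the integral of the final value of $e_k$. A $\lambda$-typical orbit ends in $U\setminus f^{-1}U$, where $\tau=1$ and $F=0$. A $\nu$-typical orbit tends to $\mathbb T$ and visits $\mathcal C$ infinitely often, so $e_k\to1$. Therefore
$$\int u\,\Xi\,d\lambda=0,\qquad\int u\,\Xi\,d\nu=1 .$$

Restrict $u\,\Xi$ to the side of $\mathbb T$ containing $w$, which halves both integrals. Split it as $\sum g_j$ by a partition of unity in the variable $\ell$, with $g_j$ supported near level $t+j$. Let $B=B(w,|{\rm Im}\,w|/2)$. By Lemma 8 and (9), for large $j$,
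$$\int g_j\,d\nu-H(B)\int g_j\,d\lambda=O(je^{-j/C}).$$
The sum of the left-hand sides over all $j$ is $1/2$. So for a fixed large $j_0$, their sum over $j\le j_0$ is at least $1/4$. To obtain $g$, take $\sum_{j\le j_0}g_j$ and subtract the multiple of the bump function on $B$ that makes its $\lambda$-integral zero. ∎

> **Lemma 10.** There are $p\in\mathbb N$ and $a>0$ such that every small dyadic square $Q$ contains a square $Q'$, $p$ generations down, with
> $$X(Q')\le\max(X(Q)-a,\,0).$$

**Proof.** Let $Q$ have side $r$. We may assume that its middle half contains a point $z\in J$. Apply Lemma 2 to the radius $r/M$, where $M$ is large, and put $r'=|Df^k(z)|\,r/M$.

If $r'$ exceeds a fixed small constant, then the image of $B(z,r/M)$ contains a disk of definite size disjoint from $J$, since $J$ is compact and nowhere dense. Pulling this disk back, we find a square $Q'$ with $X(Q')=0$.

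Otherwise the image contains a point $w'$ with $|w'-z_k|\le r'/8$ and $|{\rm Im}\,w'|\asymp r'$. The inverse branch extends to the hyperbolic $R$-ball about $w'$. By the Koebe Theorem, it maps this ball into $Q$ if $M$ is large in terms of $R$.

Lemma 1(a) takes $w'$ to a point $w\in\mathcal C$ of high level, with bounded hyperbolic derivative. So the $R$-ball about $w$ pulls back, with bounded distortion, to a subset of $Q$ of size comparable to $r$.

Pull back the function of Lemma 9 as a density. We get a bounded multiple of a test function, supported in $Q$, with $\lambda$-integral $0$ and $\nu$-integral at least $1/4$. In (9), the terms with $i\ge p$ contribute $O(2^{-p})$. So for a fixed large $p$, one of the first $p$ increments of $X$ in $Q$ has definite size. Since $X(Q)$ is the mean of $X$ over each generation, some $Q'$ has $X(Q')\le X(Q)-a$. ∎

## §5. The law of the iterated logarithm.

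Starting from a fixed fine generation, keep every $p$-th generation of squares. Let $X_k(z)$ be the value of $X$ on the $k$-th square containing $z$. This is a non-negative $\lambda$-martingale with steps bounded by some constant $b$. From any value $x>0$, it drops to at most $\max(x-a,0)$ with probability at least $4^{-p}$.

Given a square on which $X=x>0$, write $P$ and $E$ for conditional probability and expectation with respect to $\lambda$. Write $P_\nu$ for conditional probability with respect to $\nu$. For an event $A$ determined at a bounded stopping time $T$,
$$P_\nu(A)=E[X_T;A]/x.$$
Put $h_k=\sqrt{k\log\log k}$.

> **Lemma 11.**
>
> (a) Starting from the value $x$, the probability that $X$ is still positive after $n$ steps is at most $C(x+1)/\sqrt n$. Moreover, $\lambda(X_k>0)\asymp k^{-1/2}$.
>
> (b) For $\nu$-almost every point, $\limsup X_k/h_k\le C$.
>
> (c) There is $\gamma>0$ such that the set $Y_n$, on which $X_k<\gamma h_k$ for all $k\in[2^n,4^n]$, satisfies $\nu(Y_n)\le Ce^{-\sqrt n/C}$.

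**Proof.** (a) While $X>0$, each step increases the expectation of $X^2+1_{\{X=0\}}$ by a definite amount. So for $h>\max(x,b)$, the exit time $T$ from the interval $(0,h)$ satisfies
$$E\,T\le C(E\,X_T^2+1)\le C(xh+1).\tag{10}$$
The exit is upward with probability at most $x/h$. Taking $h=\sqrt n$ gives the first assertion, and hence the upper bound for $\lambda(X_k>0)$. Next,
$$\int X_k^2\,d\lambda\le C+b^2\sum_{j<k}\lambda(X_j>0)\le C\sqrt k .$$
Since $\int X_k\,d\lambda=1$, the Cauchy–Schwarz inequality gives the lower bound.

(b) A step from the value $x$ has mean zero, is at least $-x$, and so has variance at most $2b\min(b,x)$. By Taylor's formula, $e^{-C\xi^2k}\sinh\xi X_k$ is a supermartingale for $0<\xi\le1$. Stop it when $X$ first reaches $h$. This gives
$$\nu\Big(\max_{j\le k}X_j\ge h\Big)\le Ce^{C\xi^2k-\xi h/2}.$$
Take $k=2^i$, let $h$ be a large multiple of $h_k$, and put $\xi=h/(4Ck)$. The Borel–Cantelli Lemma completes the proof.

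(c) We claim that for $x\ge1$ and large $s$, the martingale rises from $x$ to at least $x+s$ within $C_2s^2$ steps with $P_\nu$-probability at least $1/6$, for some constant $C_2$.

If $x\ge2s$, the exit time from $(x-s,x+s)$ has expectation $O(s^2)$, and the exit is upward with $P$-probability at least $1/3$. On upward exits, $P_\nu\ge P$.

If $x<2s$, the exit from $(0,3s)$ is $P_\nu$-almost surely upward. By (10), its $\nu$-expected time is at most $4s\,(E\,T)/x=O(s^2)$. This proves the claim.

Suppose $X_{2^i}\ge1$, and put
$$h=\gamma h_{2^{i+1}},\qquad m=\lceil C_2h^2/2^i\rceil,\qquad s=h/m.$$
Applying the claim $m$ times, we see that $X$ reaches $h$ by time $2^{i+1}$ with $P_\nu$-probability at least $6^{-m}$. For small $\gamma$, this is at least $i^{-1/2}/C$.

By (a), $\nu(X_{2^i}<1)\le\lambda(X_{2^i}>0)\le C2^{-i/2}$. Therefore
$$\nu(Y_n)\le C2^{-n/2}+\prod_{n\le i<2n}\big(1-i^{-1/2}/C\big)\le Ce^{-\sqrt n/C}.\qquad∎$$

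**Proof of the Theorem.** The support of $\nu$ is $J$. So the squares on which $X_k>0$ all meet $J$, and their closures cover $J$. Statement (ii) now follows from Lemma 11(a).

A square $Q$ of the $k$-th generation has $\varphi({\rm diam}\,Q)\asymp\lambda(Q)h_k$. Hence Lemma 11(b) and the mass distribution principle give $\mathcal H^\varphi(J)>0$.

For the upper bound, fix a large $n$. First take the maximal squares, of generations $k\in[2^n,4^n]$, on which $X_k\ge\gamma h_k$. They are disjoint, so the sum of $\varphi({\rm diam}\,Q)$ over them is at most $C\sum\nu(Q)/\gamma\le C/\gamma$.

The rest of $J$ is covered by the closures of the squares of generation $K=2\cdot4^n$ that lie in $Y_n$ and have $X_K>0$. By Lemma 11(a), their total area is at most
$$CK^{-1/2}\big(\nu(Y_n)+\lambda(X_{4^n}>0)\big).$$
By Lemma 11(c), the sum of $\varphi({\rm diam}\,Q)$ over them is at most
$$C\sqrt{\log n}\,\big(e^{-\sqrt n/C}+2^{-n}\big),$$
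which tends to zero. This proves (i).

Finally, $\varphi(sr)/\varphi(r)\to s^2$ as $r\to0$, so $\mathcal H^\varphi|J$ transforms under $f$ by the factor $|f'|^2$. Thus (4) holds for this finite measure. As $\Xi$ is bounded away from $\mathbb T$, almost every orbit spends only finitely many moments outside any given neighborhood of $\mathbb T$. This proves (iii). ∎
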